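\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bv}{\mathbf v}
\newcommand{\ap}{\mathrm{ap}}

\title{Shock formation for arbitrarily small periodic sound waves\\ in a non-isentropic gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

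\begin{document}
\maketitle

\begin{abstract}
We study the full compressible Euler equations for a polytropic gas on the circle. We prove that every smooth state of rest, whatever its entropy profile, is a $C^\infty$ limit of initial data whose solutions form a shock in finite time. For a generic profile it is enough to perturb the pressure and the velocity. The proof tunes the entropy to a resonance of high order, at which a small sound wave acquires an attracting characteristic. Slopes grow exponentially along this characteristic, and an almost conserved wave action controls the solution until it breaks.
\end{abstract}

\section{Introduction and main results}

This article concerns the breaking of small periodic sound waves. In Lagrangian coordinates, smooth one-dimensional motions of a polytropic gas satisfy
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad s_t=0,\qquad p=e^{s}v^{-\gamma},\qquad x\in\R/\Z.
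\end{equation}
Here $v$ is the specific volume, $u$ the velocity, $p$ the pressure, $s$ the entropy, and $\gamma>1$. For every constant $\bar p>0$ and every function $\bar s(x)$, the \emph{quiet state} $(p,u,s)=(\bar p,0,\bar s)$ is a stationary solution. We ask whether all sufficiently small smooth perturbations of a quiet state can remain smooth forever.

When the entropy is constant the answer is negative, since every small nonconstant periodic wave breaks \cite{Lax}. The same is true of small compactly supported acoustic disturbances of a constant state on the line \cite{John,Liu}, and three-dimensional counterparts were obtained recently in \cite{KWYY,Full}. A periodic entropy profile changes the picture. Waves are reflected again and again, and these reflections compete with steepening. This was discovered in the weakly nonlinear theory of Majda, Rosales and Schonbek \cite{MR,MRS}, whose equations have non-breaking solutions \cite{Pego}. Temple and Young \cite{TY} then constructed time-periodic, shock-free solutions of the Euler equations themselves, near nonresonant quiet states.

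In the other direction, the blow-up theorems for variable entropy \cite{Chen,CYZ,CPZ} require the initial compression to exceed a threshold determined by the entropy. To our knowledge, it has remained open whether a general quiet state has a $C^\infty$ neighborhood made of global smooth solutions. Our main result is that no quiet state has one.

We say that a smooth solution \emph{forms a shock} if its lifespan $T^*$ is finite, its values stay in a compact set away from vacuum, and $\|(p_x,u_x)(t)\|_{L^\infty}$ is unbounded as $t\to T^*$.

\begin{theorem}\label{main}
Let $\bar p>0$ and $\bar s\in C^\infty(\R/\Z)$. For every $k\in\N$ and every $\eta>0$, there is a nonempty open set of smooth initial data with
\[
\|(p_0-\bar p,\,u_0,\,s_0-\bar s)\|_{C^k}<\eta
\]
whose solutions form a shock and satisfy $\sup_{t<T^*}\|(p-\bar p,u)(t)\|_{L^\infty}<\eta$.
\end{theorem}

For most profiles, in the sense of Baire, the entropy can be left unchanged.

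\begin{theorem}\label{generic}
Let $\bar p>0$. There is a dense $G_\delta$ subset $\mathcal G$ of $C^\infty(\R/\Z)$ with the following property. For every $\bar s\in\mathcal G$, $k\in\N$ and $\eta>0$, there are smooth $p_0,u_0$ with $\|(p_0-\bar p,u_0)\|_{C^k}<\eta$ such that the solution with data $(p_0,u_0,\bar s)$ forms a shock and satisfies $\sup_{t<T^*}\|(p-\bar p,u)(t)\|_{L^\infty}<\eta$.
\end{theorem}

These statements concern the stability of quiet states. We do not claim that generic small data break, nor that the individual solutions of \cite{TY} are unstable.

The topology is the essential point. A wave of frequency $N$ and slope $\delta$ needs a time $\delta^{-1}$ to steepen, while reflections detune it from its harmonics in a time of order $N$. Direct steepening therefore requires $\delta N\gtrsim1$, which fails for data that are small in $C^2$. A different mechanism is needed.

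\subsection{Resonant profiles and attracting characteristics}

In a quiet state the acoustic characteristics are periodic, and we normalize their frequency to one. Consider a wave of amplitude $\e$ built on two acoustic modes whose frequencies satisfy
\[
q\omega_1+\omega_2\in\N .
\]
After averaging, its characteristics obey an equation $\dot\vartheta=-\kappa\sin\vartheta$, where $\kappa$ is proportional to $\e^{q+1}$. If $\kappa\neq0$, one of them is attracting, and a disturbance of the slope placed there grows like $e^{2\kappa t}$. This turns a slope as small as any given power of $\e$ into a shock, in a time $O(\e^{-q-1}|\log\e|)$.

There are two difficulties. First, $q$ must be large if the resonance is to be reached by a small change of the entropy, so we must show that a normal form coefficient of arbitrarily high order does not vanish. We give the entropy a weak singularity, and we show that a single reflection at that point dominates the coefficient as $\omega_2\to\infty$. The singularity is then smoothed out.

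Second, the solution must be followed for a time far longer than $\e^{-2}$, during which its derivatives grow. We measure the error in $H^{-1/2}$. This is the norm of the wave action, which is insensitive to the compression of characteristics, and we show that it has a modification conserved by the linearized flow to all orders in $\e$.

\subsection{Comparison with instabilities of transport equations}

Exponential growth caused by an attracting characteristic is classical for the linear string with a periodically moving end \cite{Cooper}. Rivi\`ere and Rotolo \cite{RR} reduce resonant perturbations of periodic transport equations to an averaged vector field, and prove exponential growth of Sobolev norms when this field is Morse--Smale, even under small non-decaying perturbations. Paragraph~\ref{ss.char} uses a one-dimensional version of that reduction, carried to order $q+1$. Maspero and Murgante \cite{MM} obtain large finite growth of Sobolev norms for a quasilinear Schr\"odinger equation, from an effective transport operator generated by two modes. Here the growth is continued up to a singularity. We also use the decoupled Riccati equations of \cite{Chen,CYZ}, and a formal version of the superadiabatic projections of \cite{Nenciu}.

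\paragraph{Organization of the article.}
Section~\ref{s.setting} introduces the coordinates, a blow-up criterion and the spectral facts that we need. Section~\ref{s.profiles} shows that resonant profiles are dense. Section~\ref{s.normal} constructs the approximate solution and proves the wave action estimate. Both theorems are proved in Section~\ref{s.shock}.

\section{Review of the acoustic setting}\label{s.setting}

We first put \eqref{euler} in a conservative and in a diagonal form. We then recall the equations for the slopes, and finally study how the acoustic frequencies depend on the entropy. Throughout, we use the classical local theory \cite{Majda}: smooth solutions depend continuously on their data, and they can be continued as long as they stay bounded in $C^1$ and away from vacuum.

\subsection{Travel time coordinates}

Set $P=p-\bar p$, $a^2=\gamma^{-1}\bar p^{-1-1/\gamma}$, and
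\[
F(P)=a^{-2}\big(\bar p^{-1/\gamma}-(\bar p+P)^{-1/\gamma}\big),\qquad \sigma=a\,e^{s/(2\gamma)},\qquad \tau=\frac1{2\pi}\int_0^1\sigma\,dx .
\]
Then $F(0)=0$, $F'(0)=1$ and $F''<0$. We use the coordinate $y=\tau^{-1}\int_0^x\sigma\in\T=\R/2\pi\Z$, and we rename $t/\tau$ as $t$. System \eqref{euler} becomes
\begin{equation}\label{euler2}
\sigma F(P)_t+u_y=0,\qquad u_t+\sigma P_y=0 .
\end{equation}
Every positive smooth function $\sigma(y)$ comes from exactly one profile $s(x)$, and this correspondence is continuous in both directions for each $C^k$ topology. We fix the mean of $\log\sigma$ and describe the profile by the zero-mean function
\[
\rho=\sigma'/(2\sigma).
\]

The unknown $\bv=(\bv_1,\bv_2)=(\sqrt\sigma F(P),u/\sqrt\sigma)$ satisfies
\begin{equation}\label{cons}
\bv_t=\cD\big(\bv+(Q(y,\bv_1),0)\big),\qquad \cD(f,g)=(-g'-\rho g,\,-f'+\rho f),
\end{equation}
where $Q(y,f)=\sqrt\sigma F^{-1}(f/\sqrt\sigma)-f=O(f^2)$. The operator $\cD$ is elliptic and skew-adjoint on $L^2(\T)^2$. Its kernel is spanned by $(\sqrt\sigma,0)$ and $(0,1/\sqrt\sigma)$. The space $\cH=(\ker\cD)^\perp$ is invariant under \eqref{cons}.

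For the diagonal form, let $\psi=\int_0^P\sqrt{F'}$. We regard $c=F'(P)^{-1/2}$ and $n=1/c$ as functions of $\psi$, so that $c(0)=1$ and $c'>0$. The variables $R=\sqrt\sigma\psi+u/\sqrt\sigma$ and $L=\sqrt\sigma\psi-u/\sqrt\sigma$ satisfy
\begin{equation}\label{diag}
R_y=-nR_t+\rho L,\qquad L_y=nL_t+\rho R,\qquad \psi=\frac{R+L}{2\sqrt\sigma}.
\end{equation}

\subsection{Riccati equations}

Let $D_\pm=\partial_t\pm c\partial_y$, $\alpha_+=R_y-\rho L$ and $\alpha_-=L_y-\rho R$. From \eqref{diag} we get
\[
\psi_y=\frac{\alpha_++\alpha_-}{2\sqrt\sigma},\qquad D_\pm\psi=\pm\frac{c\,\alpha_\mp}{\sqrt\sigma},\qquad D_\pm\alpha_\pm=\mp c_y\alpha_\pm\mp\rho c\,\alpha_\mp .
\]
With $K(\psi)=\int_0^\psi\sqrt c$, define
\[
A=\frac{c'}{2\sqrt{c\sigma}},\qquad B=(\sqrt\sigma)'K,\qquad E=c\,(\sqrt\sigma)''K,\qquad Y_\pm=\pm(\sqrt c\,\alpha_\pm+B).
\]
The three identities above give
\begin{equation}\label{riccati}
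D_\pm Y_\pm=-A(Y_\pm\mp B)^2+E,\qquad 2A(Y_\pm\mp B)=\pm2c_y-D_\pm\log c .
\end{equation}
This is the decoupling of \cite{Chen,CYZ}. What matters is that $A>0$, and that $A,B,E$ depend only on $(y,\psi)$.

\begin{lemma}\label{criterion}
There are $\eta_0,C>0$, locally uniform in $\sigma\in C^2$, with the following property. Suppose that at some time $t_0$ a smooth solution satisfies $\|(R,L)\|_{L^\infty}\le\eta\le\eta_0$, and that $Y_+$ or $Y_-$ is smaller than $-1/2$ at some point. Then it forms a shock before time $t_0+C$, and $\|(R,L)\|_{L^\infty}\le C\eta$ on $[t_0,T^*)$.
\end{lemma}

\begin{proof}
We have $D_+R=c\rho L$ and $D_-L=-c\rho R$. On a time interval of any fixed length, Gronwall's lemma gives $(R,L)=O(\eta)$, and hence $B,E=O(\eta)$. Along the characteristic through the given point, \eqref{riccati} yields $\dot Y\le-a_0Y^2$, where $a_0>0$ does not depend on that length if $\eta_0$ is small. So the solution cannot stay smooth beyond $t_0+2/a_0$.
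\end{proof}

\subsection{The acoustic spectrum}

In this paragraph $\rho$ is only assumed continuous. By \emph{frequencies} we mean the positive eigenvalues of $-i\cD$. The spectrum is symmetric, and the number of eigenvalues in a unit interval is bounded. Eigenfunctions can be taken of the form $(f,ig)$, with $f,g$ real and
\begin{equation}\label{eigen}
f'=\rho f+\omega g,\qquad g'=-\rho g-\omega f .
\end{equation}
If $\int (f^2+g^2)=1$, the first variation of a simple frequency is
\begin{equation}\label{variation}
\delta\omega=-2\int_\T fg\,\delta\rho .
\end{equation}
A double frequency can be split by a small smooth perturbation. Indeed, for $\delta\rho=\phi'$ the right side of \eqref{variation} equals $2\omega\int\phi\,(g^2-f^2)$. This is an indefinite form on the eigenspace when $\phi\ge0$ is concentrated near a point.

The next lemma rests on the classical identities for products of eigenfunctions; compare \cite{PT}. We write $C^\infty_0$ for the smooth functions with zero mean.

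\begin{lemma}\label{relations}
Suppose that $\rho_1$ is not real analytic, and let $\Phi$ be a nontrivial integer combination of simple frequencies, defined near $\rho_1$. Then $d\Phi(\rho_1)\ne0$. Moreover, there are $\rho\in\rho_1+C^\infty_0$ arbitrarily close to $\rho_1$, with $\Phi(\rho)=\Phi(\rho_1)$, such that
\begin{equation}\label{NR}
\begin{gathered}
\text{every integer combination of distinct frequencies of $\rho$}\\
\text{that has a rational value is proportional to $\Phi$.}
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We first show that, for non-analytic $\rho$, the products $f_ag_a$ attached to finitely many distinct frequencies $\omega_a$ are linearly independent modulo constants. By \eqref{eigen},
\[
(fg)'=-\omega(f^2-g^2),\quad (f^2+g^2)'=2\rho(f^2-g^2),\quad (f^2-g^2)'=2\rho(f^2+g^2)+4\omega fg .
\]
Suppose that $\sum c_af_ag_a$ is constant. Then $\sum c_a\omega_a(f_a^2-g_a^2)=0$, the sum $\sum c_a\omega_a(f_a^2+g_a^2)$ is a constant $I$, and
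\[
I\rho+2\sum c_a\omega_a^2f_ag_a=0 .
\]
If $I\neq0$, substituting this expression of $\rho$ in \eqref{eigen} gives an autonomous polynomial system, so $\rho$ is analytic. Hence $I=0$ and $\sum c_a\omega_a^2f_ag_a=0$. By iteration $\sum c_a\omega_a^{2m}f_ag_a=0$ for all $m\ge1$. No $f_ag_a$ vanishes identically, so every $c_a$ is zero.

In particular, $d\Phi(\rho_1)$ is nonzero on some trigonometric polynomial with zero mean. Near $\rho_1$, the level set $\Sigma$ of $\Phi$ in $\rho_1+C_0^\infty$ is a graph in that direction over an open subset of a closed hyperplane. It is therefore a Baire space, in which non-analytic profiles are dense.

Label the frequencies in increasing order, with multiplicity, and fix finitely many labels. On an open dense subset of $\Sigma$ their multiplicities are locally constant. There they are differentiable along $\Sigma$, and \eqref{variation} holds. Suppose that a combination of distinct frequencies is constant on an open part of this subset. Differentiating at a non-analytic point shows that it is proportional to $\Phi$. There are countably many combinations and rational values, so Baire's theorem concludes.
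\end{proof}

\section{Construction of resonant profiles}\label{s.profiles}

We now define the coefficient that governs the averaged motion of characteristics. Let $\omega_1,\omega_2$ be distinct simple frequencies, with eigenfunctions $(f_m,ig_m)$, $m=1,2$. Suppose that
\begin{equation}\label{res}
\Phi:=q\omega_1+\omega_2=j\in\N
\end{equation}
for an integer $q\ge2$. For $0\le\ell\le q$ and $\ell'\in\{0,1\}$, suppose also that
\begin{equation}\label{finite}
\begin{aligned}
&\ell\omega_1+\ell'\omega_2\ \text{ is not a frequency if }\ell+\ell'\ge2,\\
&\ell\omega_1+\ell'\omega_2\notin\Z\ \text{ unless }(\ell,\ell')\in\{(0,0),(q,1)\}.
\end{aligned}
\end{equation}
Consider polynomials in $z_1,z_2$ with coefficients periodic in $y$, modulo $z_1^{q+1}$ and $z_2^2$, and let $\partial_t$ act by $\partial_tz_m=i\omega_mz_m$. By the first line of \eqref{finite}, system \eqref{diag} has a unique such solution without constant term whose linear part is $\sum_m(f_m+ig_m,f_m-ig_m)z_m$. By the second line, there is a unique $\cC\in\C$ for which
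\begin{equation}\label{defC}
n-1+(\partial_y+n\partial_t)\chi=\cC\,e^{-ijy}z_1^qz_2
\end{equation}
has a solution $\chi$ of the same kind. It is computed by solving finitely many linear periodic differential equations, so it depends continuously on $\rho\in C^0$ along \eqref{res}.

\begin{definition}\label{def.res}
A smooth profile $\rho$ is \emph{resonant} if it has two simple frequencies satisfying \eqref{res} and \eqref{finite}, such that $d\Phi(\rho)\ne0$, \eqref{NR} holds, and $\cC\ne0$.
\end{definition}

The goal of this section is the following statement.

\begin{proposition}\label{dense}
Resonant profiles are dense in $C_0^\infty$.
\end{proposition}

We fix $k\ge3$ and approximate a given smooth profile in $C^{k-1}$. The low mode is chosen in paragraph~\ref{ss.low}. High frequencies are analyzed in paragraph~\ref{ss.high}, and the two are combined in paragraph~\ref{ss.dense}.

\subsection{Choice of the low mode}\label{ss.low}

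By splitting and by Lemma~\ref{relations}, we may assume that the lowest frequency $\omega=\omega_1$ is simple and not an integer. The coefficient of $z_1$ in $n$ is $n_1=n'(0)f_1/\sqrt\sigma$, which is not constant by \eqref{eigen}. Let $\beta_\pm$ be the periodic solutions of
\begin{equation}\label{beta}
\beta_\pm'=\mp(n_1+i\omega\beta_\pm).
\end{equation}
If $\beta_+\equiv\beta_-$, adding the two equations shows that this function is constant, and then so is $n_1$. We may therefore place the origin so that
\[
b:=\beta_-(0)-\beta_+(0)\neq0 .
\]
These properties persist under perturbations that are small in $C^0$. We make three more small changes.

First, we add a function with zero mean which is smooth on $[0,2\pi]$ and of class $C^{k-1}$ on $\T$, and whose $k$-th derivative jumps at $0$. The profile is now non-analytic.

Second, we use a smooth perturbation to move $\omega$ to a fraction $j'/q$ in lowest terms, with
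\[
q\ge2k+4 .
\]

Third, we apply Lemma~\ref{relations} to the combination $\omega_1$, so that none of $2\omega,\dots,q\omega$ is a frequency.

We embed the resulting profile in a family $\rho+\mu\rho^\sharp$, with $\rho^\sharp\in C_0^\infty$ and $d\omega/d\mu\neq0$. All estimates in the next two paragraphs are uniform for small $\mu$.

\subsection{Reflection of a high mode}\label{ss.high}

Let $\lambda=\omega_2$ be large and put $h=1/\lambda$. Write
\[
(R,L,\chi)=(R^0,L^0,\chi^0)+z_2(R^1,L^1,\chi^1),\qquad z_1=h\zeta,\qquad \cN=\zeta\partial_\zeta .
\]
The components of $W=(R^1,h\chi^1,L^1)$ take values in $\C[\zeta]/(\zeta^{q+1})$, and $\partial_t$ acts on them as $i\lambda+i\omega\cN$. If $\cC=0$, the terms of \eqref{diag} and \eqref{defC} that are linear in $z_2$ read
\begin{equation}\label{system}
W'=\Big(i\lambda S+\sum_{m=0}^{k+1}h^mM_m(y)+O(h^{k+2})\Big)W,\qquad S=\operatorname{diag}(-1,-1,1).
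\end{equation}
The entries of $M_m$ are polynomials in the operators $\zeta,\cN$, of total degree at most $m+1$. Their coefficients are smooth on $[0,2\pi]$ and of class $C^{k-1}$ on $\T$. Denoting the elementary matrices by $E_{ab}$, we have
\begin{equation}\label{M01}
M_0=i(n_1\zeta+\omega\cN)S+\rho(E_{13}+E_{31}),\qquad M_1\big|_{\zeta=0}=-\frac{n'(0)}{2\sqrt\sigma}(E_{21}+E_{23}).
\end{equation}

The first and third rows of \eqref{system} form a closed system, which makes sense for every large $\lambda$ and does not involve $\cC$. The second row involves $\chi^0$, whose coefficient of $z_1^q$ has size $O(\operatorname{dist}(q\omega,\Z)^{-1})$. We only use that row when this distance is comparable to $h$. This coefficient then contributes $O(h^q)$, which is part of the remainder.

We separate the first two components from the third by the usual block diagonalization \cite{Wasow}. Put $W=(I+\sum_{m=1}^{k+2}h^mK_m)\widetilde W$. The block off-diagonal matrices $K_m$ and the block diagonal matrices $\Delta_m$ are determined recursively by
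\[
\Delta_m-i[S,K_{m+1}]=M_m-K_m'+\sum_{a=0}^{m-1}(M_aK_{m-a}-K_{m-a}\Delta_a),\qquad K_0=0 .
\]
On $[0,2\pi]$, the function $\widetilde W$ satisfies \eqref{system} with $\Delta_m$ in place of $M_m$. By induction, $K_m$ has total degree at most $m$, and $\Delta_m$ has total degree at most $m+1$.

The same induction shows that $K_m$ involves derivatives of the $M_a$ of order at most $m-2$, apart from nonzero constant multiples of $\rho^{(m-1)}$ in its entries $(1,3)$ and $(3,1)$. Thus $K_1,\dots,K_k$ take the same values at $0$ and $2\pi$, whereas
\[
K_{k+1}(2\pi)-K_{k+1}(0)=\mathfrak r_+E_{13}+\mathfrak r_-E_{31},\qquad \mathfrak r_\pm\in\C\setminus\{0\}.
\]

Finally, put $\widetilde W=\operatorname{diag}(e^{i\beta_+\zeta},e^{i\beta_+\zeta},e^{i\beta_-\zeta})\widehat W$. By \eqref{beta}, this replaces $\Delta_0$ by $i\omega\cN S$, which preserves each power of $\zeta$. In the other $\Delta_m$ it replaces $\cN$ by $\cN+i\beta_\pm\zeta$, which does not increase the total degree. Hence, for $1\le m\le k+1$, the term of order $h^m$ raises powers of $\zeta$ by at most $2m$.

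Let $V=\widehat W(0)$. The solution $W$ is periodic if and only if
\begin{equation}\label{periodic}
V=\Big(I+h^{k+1}\big(\mathfrak r_+e^{ib\zeta}E_{13}+\mathfrak r_-e^{-ib\zeta}E_{31}\big)+O(h^{k+2})\Big)\mathcal MV,
\end{equation}
where $\mathcal M$ is the propagator of the block diagonal system from $0$ to $2\pi$. No operator in \eqref{periodic} lowers powers of $\zeta$. Duhamel's formula gives two properties of $\mathcal M$.
\begin{itemize}
\item[(a)] For $\ell>\ell'$, the part of $\mathcal M$ that maps $\zeta^{\ell'}$ to $\zeta^\ell$ is $O(h^{\lceil(\ell-\ell')/2\rceil})$.
\item[(b)] Up to $O(h^2)$, the part that maps $\zeta^\ell$ to itself is
\[
\begin{pmatrix}
e^{-i\phi_\ell}(1+ih\Gamma)&0&0\\
-h\Gamma'e^{-i\phi_\ell}&e^{-i\phi_\ell}&0\\
0&0&e^{i\phi_\ell}(1-ih\Gamma)
\end{pmatrix},
\]
where $\phi_\ell=2\pi(\lambda+\ell\omega)$, $\Gamma=\frac12\int_\T\rho^2>0$ and $\Gamma'=\frac{n'(0)}2\int_\T\sigma^{-1/2}\neq0$.
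\end{itemize}
For (b) we used \eqref{M01} and $K_1=\frac{i\rho}2(E_{31}-E_{13})$.

\subsection{Proof of Proposition \ref{dense}}\label{ss.dense}

\paragraph{Tuning.}
Consider the first and third components of \eqref{periodic}. The part that maps $\zeta^\ell$ to itself is conjugate to the monodromy matrix of \eqref{eigen} at the value $\lambda+\ell\omega$. If $\lambda$ is a large frequency, property (b) with $\ell=0$ gives
\begin{equation}\label{detune}
\operatorname{dist}(\lambda,\Z)=\frac{\Gamma h}{2\pi}+O(h^2).
\end{equation}
Since $\mathfrak r_+\neq0$, the monodromy is not the identity, so $\lambda$ is simple.

The function $q\omega(\mu)-j'$ changes sign at $\mu=0$. By \eqref{detune} and the intermediate value theorem, there are parameters $\mu\to0$ and frequencies $\lambda\to\infty$ for which \eqref{res} holds. Along this sequence $e^{i\phi_q}=1$, while $e^{i\phi_\ell}$ stays away from $1$ for $0<\ell<q$. Together with (b), \eqref{detune} and paragraph~\ref{ss.low}, this proves \eqref{finite}. It also shows that $\operatorname{dist}(q\omega,\Z)$ is comparable to $h$.

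\paragraph{Non-vanishing of the coefficient.}
Suppose that $\cC=0$ along a subsequence. Then \eqref{periodic} holds. Write $V=\sum_\ell(r_\ell,\xi_\ell,l_\ell)\zeta^\ell$. The constant terms of $R^1$ and $L^1$ are complex conjugate, so we can normalize the eigenfunction so that $|r_0|,|l_0|\to1$. We may add a multiple of $e^{-ijy}\zeta^q$ to $\chi^1$, and we use this to arrange $\xi_q=0$.

The second row of \eqref{periodic} at degree zero, together with \eqref{detune}, gives $\xi_0=O(1)$. For $0<\ell<q$, the equations at degree $\ell$ are uniformly invertible. By (a) and induction,
\[
(r_\ell,\xi_\ell,l_\ell)=O\big(h^{\min(\lceil\ell/2\rceil,\,k+1)}\big).
\]
Since $q\ge2k+4$, the degrees below $q$ contribute $O(h^{k+2})$ to the coefficient of $\zeta^q$ in $\mathcal MV$.

The first and third rows at degree $q$ now give $r_q,l_q=O(h^k)$, because $\Gamma\neq0$. With this bound, the first two rows become
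\begin{align*}
-ih\Gamma\,r_q&=h^{k+1}\,\mathfrak r_+\frac{(ib)^q}{q!}\,l_0+O(h^{k+2}),\\
h\Gamma'\,r_q&=O(h^{k+2}).
\end{align*}
As $b\ne0$, the first equation says that $|r_q|$ is comparable to $h^k$. The second says that $r_q=O(h^{k+1})$. This is a contradiction, so $\cC\neq0$ for all large $\lambda$ in the sequence.

\paragraph{Smoothing.}
Fix one such profile. It is not analytic, so $d\Phi\neq0$ by Lemma~\ref{relations}. We approximate it in $C^{k-1}$ by smooth non-analytic profiles, and we restore \eqref{res} by adding a small multiple of a fixed trigonometric polynomial. Simplicity, \eqref{finite}, $d\Phi\neq0$ and $\cC\neq0$ persist. A last application of Lemma~\ref{relations} gives \eqref{NR}. \qed

\section{The resonant normal form}\label{s.normal}

From now on we fix a resonant profile $\rho_*$, and constants may depend on it. In this section we construct a small approximate solution with an attracting characteristic. We then compare true solutions with it in $H^{-1/2}$.

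\begin{proposition}\label{normal}
Let $M\ge q+2$. For small $\e>0$, there are profiles $\rho_\e$, converging to $\rho_*$ in $C^\infty$, and real functions $\bv_{\ap}(t)\in\cH$ with the following properties. All remainders are uniform in $t\in\R$, together with their derivatives.
\begin{enumerate}
\item The function $\bv_{\ap}$ is $O(\e)$ and solves \eqref{cons} for $\rho_\e$ up to $O(\e^{M})$. Its first component is even in $t$.
\item There are a number $\kappa$ comparable to $\e^{q+1}$ and a function $\vartheta:\R\times\T\to\T$ such that
\begin{equation}\label{slow}
\vartheta_y=-j+O(\e),\qquad (\partial_t+c_{\ap}\partial_y)\vartheta=-\kappa\sin\vartheta+O(\e\kappa),
\end{equation}
where $c_{\ap}$ is the sound speed of $\bv_{\ap}$.
\end{enumerate}
\end{proposition}

We work with a family $\rho_*+\mu\rho^\sharp$ along which $d\Phi/d\mu\ne0$. The divisors that we invert below are nonzero at $\mu=0$ by \eqref{NR}. Up to any fixed order, only finitely many of them can be close to zero, so the constructions are uniform for small $\mu$.

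\subsection{The approximate solution}

We look for a real formal solution of \eqref{cons} of the form
\[
\bv(z)=\sum_{\alpha,\beta\in\N^2}\bv_{\alpha\beta}(y)z^\alpha\bar z^\beta,\qquad \dot z_m=i\Omega_m(|z_1|^2,|z_2|^2)\,z_m,\qquad \Omega_m(0)=\omega_m,
\]
with values in $\cH$ and leading part $2\operatorname{Re}\sum_m(f_m,ig_m)z_m$. At each order we must invert $i\nu-\cD$ on $\cH$, where $\nu=(\alpha-\beta)\cdot(\omega_1,\omega_2)$. By \eqref{NR} and $j\ne0$, this is possible unless $\pm(\alpha-\beta)$ is one of the two coordinate vectors. In that case the one-dimensional obstruction is removed by choosing the next coefficient of $\Omega_m$.

The operator $-i\cD$ preserves the pairs whose first component is real and whose second component is imaginary, and $Q$ involves only the first component. By induction, every $\bv_{\alpha\beta}$ is such a pair, and the coefficients of $\Omega_m$ are real. We truncate at degree $M$ and take $z_m(t)=\e e^{i\Omega_mt}$. This proves the first item of Proposition~\ref{normal}, for every small $\mu$.

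\subsection{Averaging of the characteristics}\label{ss.char}

With $n$ evaluated on this solution, we solve
\begin{equation}\label{avg}
n-1+(\partial_y+n\partial_t)\chi=d(|z_1|^2,|z_2|^2)+2\operatorname{Re}\big(\cC(\mu)e^{-ijy}z_1^qz_2\big)+O(|z|^{q+2})
\end{equation}
for real polynomials $\chi$ and $d$ without constant term. At each order we must invert $\partial_y+i\nu$ on periodic functions. At $\mu=0$, the number $\nu$ is an integer only if $\alpha-\beta\in\Z(q,1)$. Up to degree $q+1$, this leaves the terms with $\alpha=\beta$, whose means define $d$, and one Fourier mode of the term $z_1^qz_2$ and of its conjugate.

Setting $\bar z=0$ in these formal identities gives back \eqref{defC}. Hence $\cC(0)=\cC\ne0$.

Put $\Omega=q\Omega_1+\Omega_2$. At $|z_m|=\e$ we have $\Omega(1+d)=\Phi(\mu)+O(\e^2)$. We can therefore choose $\mu=\mu(\e)\to0$ so that $\Omega(1+d)=j$, and this defines $\rho_\e$. Set
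\[
\vartheta=\Omega t-jy+\Omega\chi+\arg\cC(\mu)-\frac\pi2,\qquad \kappa=2\Omega|\cC(\mu)|\e^{q+1}.
\]
By \eqref{avg}, $(\partial_y+n\partial_t)\vartheta=-\kappa\sin\vartheta+O(\e\kappa)$. Multiplying by $c_{\ap}=1+O(\e)$ gives \eqref{slow}. This completes the proof of Proposition~\ref{normal}. \qed

\subsection{Wave action estimate}

Let $\bv=\bv_{\ap}+w$ be a smooth solution of \eqref{cons} with $w(0)\in\cH$. We write
\[
X(t)=\|w(t)\|_{H^{-1/2}},\qquad G(t)=\|w(t)\|_{W^{1,\infty}} .
\]
We shall use the inequalities
\begin{equation}\label{interp}
\|w\|_{L^\infty}^2\lesssim XG,\qquad \|w\|_{L^2}^2\lesssim X^{4/3}G^{2/3},\qquad \|w_1^2\|_{H^{1/2}}\lesssim XG .
\end{equation}
The first holds because the $m$-th dyadic block of $w$ is bounded by $C\min(2^mX,2^{-m}G)$. The second is interpolation between $H^{-1/2}$ and $H^1$. For the third, let $S_m$ be the dyadic low-pass filters, and write
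\[
w_1^2=\sum_m(S_mw_1-S_{m-1}w_1)(S_mw_1+S_{m-1}w_1).
\]
The first factor is $O(2^{-m}G)$ in $L^\infty$. The second is bounded in $L^2$ by $2^{m/2}x_m$, with $\|x\|_{\ell^2}\lesssim X$. The product has spectrum in a ball of radius $C2^m$, and the claim follows.

\begin{lemma}\label{action}
Let $G_0>0$. There is $C_0$, independent of $M$, such that the following holds when $\e$ is small in terms of $M$. If $\|w\|_{L^\infty}\le\e$ and $G\le G_0$ on $[0,T]$, then
\[
X(T)\le C_M(1+T)^3\Big(X(0)+\e^M+\sup_{[0,T]}X^{4/3}\Big)\exp\Big(C_0\int_0^TG\,dt\Big).
\]
\end{lemma}

\begin{proof}
The difference $w$ satisfies
\begin{equation}\label{eqw}
w_t=\cL w+\cD(\mathcal R,0)+O(\e^M),\qquad \cL=\cD(I+\mathcal A),
\end{equation}
where $\mathcal A=\operatorname{diag}(\partial_fQ(y,\bv_{\ap,1}),0)$. The remainder $\mathcal R$ is a smooth multiple of $w_1^2$, plus a cubic term whose Lipschitz norm is $O(\|w\|_{L^\infty}^2G)$. By \eqref{interp},
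\begin{equation}\label{rem}
\|\mathcal R\|_{H^{1/2}}\lesssim XG,\qquad \|\mathcal R\|_{L^1}\lesssim X^{4/3}.
\end{equation}
On the complexification of $\cH$, consider the Hermitian form $\mathfrak b(w,w')=\langle(-i\cD)^{-1}w,w'\rangle$. It is bounded on $H^{-1/2}$. Since $\mathcal A$ is symmetric,
\begin{equation}\label{krein}
\mathfrak b(\cL w,w')+\mathfrak b(w,\cL w')=0 .
\end{equation}

\emph{Step 1: an almost invariant projection.}
Use an orthonormal eigenbasis of $-i\cD$ in $\cH$, with eigenvalues $\lambda_a$. Say that a matrix has order $m$ if its entries are
\[
O\big(|\lambda_a|^m(1+\big||\lambda_a|-|\lambda_b|\big|)^{-N}\big)\quad\text{for every }N.
\]
Orders add under composition, and Schur's test shows that such a matrix maps $H^\varsigma$ to $H^{\varsigma-m}$ for all $\varsigma$. Multiplication by a smooth matrix has order $0$. Indeed, $\cD^2$ is $\partial_y^2$ plus a potential, so the $N$-fold commutator with $\cD^2$ is a differential operator of order at most $N$. Consequently the Taylor coefficients of $\cL$ in $(z,\bar z)$ have order $1$.

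Let $\Pi_0$ be the spectral projection on the positive eigenvalues other than $\omega_1,\omega_2$. Write $\cL$ in blocks with respect to $\operatorname{ran}\Pi_0\oplus\ker\Pi_0$. The graph of an operator $\Xi:\operatorname{ran}\Pi_0\to\ker\Pi_0$ is invariant under $\partial_t-\cL$ when
\[
\dot\Xi=\cL_{21}+\cL_{22}\Xi-\Xi\cL_{11}-\Xi\cL_{12}\Xi .
\]
We solve this equation in formal series in $(z,\bar z)$ without constant term, with coefficients of order $0$. At each step, the entries of a matrix of order $1$ are divided by $\nu+\lambda_a-\lambda_b$. Here $\lambda_a$ is a frequency other than $\omega_1,\omega_2$, and $\lambda_b$ is negative or equal to $\omega_1$ or $\omega_2$. These divisors do not vanish, by \eqref{NR}. For fixed $\nu$ they are therefore bounded below by a multiple of $|\lambda_a|+|\lambda_b|$, so the quotient has order $0$.

The same argument gives an invariant graph over $\ker\Pi_0$. Let $\Pi$ be the formal projection on the first graph along the second, truncated at degree $M$. Then $\Pi-\Pi_0$ is $O(\e)$ and of order $0$, while $\dot\Pi-[\cL,\Pi]$ is $O(\e^M)$ and of order $1$. By \eqref{eqw}, \eqref{rem} and \eqref{krein}, the quantity $\mathcal I=\mathfrak b(\Pi w,\Pi w)$ satisfies
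\begin{equation}\label{dI}
|\dot{\mathcal I}|\le CGX^2+C_M\e^MX .
\end{equation}
Here $C$ is independent of $M$, because $\Pi$ and $\bv_{\ap}$ have bounds independent of $M$ once $\e$ is small.

\emph{Step 2: the two excited modes.}
Differentiate $\bv(z(t))$ with respect to the four real coordinates of $z(0)$. This gives smooth functions $e_1,\dots,e_4$ of size $O(1+t)$, which solve $\partial_te=\cL e$ up to $O((1+t)\e^M)$. Hence
\[
\Big|\frac d{dt}\mathfrak b(w,e_i)\Big|\le C_M(1+t)(\e^M+X^{4/3}).
\]
The inverse of $\partial z(t)/\partial z(0)$ is also $O(1+t)$. Moreover, up to $O(\e)$, the derivatives of $\bv(z)$ in $(z,\bar z)$ are the eigenfunctions for $\pm\omega_1,\pm\omega_2$. For $t\le T$, the component $w_c$ of $w$ on these four modes therefore satisfies
\begin{equation}\label{center}
\|w_c\|\le C_M(1+T)^3\Big(X(0)+\e^M+\sup_{[0,T]}X^{4/3}\Big)+C_M\e X .
\end{equation}

\emph{Step 3: conclusion.}
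Since $w$ is real, $X^2$ is comparable to $\mathfrak b(\Pi_0w,\Pi_0w)+\|w_c\|^2$, and hence to $\mathcal I+\|w_c\|^2$. In \eqref{dI} we bound $C_M\e^MX$ by $C_M^2(1+T)\e^{2M}+X^2/(1+T)$. The lemma follows from \eqref{dI}, \eqref{center} and Gronwall's inequality.
\end{proof}

\section{Instability and formation of shocks}\label{s.shock}

We now add to the approximate solution a very small oscillation, which is compressive on the attracting characteristic. The following proposition shows that the resulting solution reaches the situation of Lemma~\ref{criterion}. We prove it in the next three paragraphs and then deduce the theorems.

\begin{proposition}\label{break}
Let $\rho_*$ be resonant and $k\ge3$. For small $\e$, there are profiles $\rho_\e\to\rho_*$ in $C^\infty$ and smooth solutions of \eqref{cons} on intervals $[0,T_2]$, with $T_2=O(\e^{-q-1}|\log\e|)$, such that
\[
\|\bv(0)\|_{C^k}+\sup_{[0,T_2]}\|\bv\|_{L^\infty}=O(\e),\qquad \min_{\pm,\,y}Y_\pm(T_2,y)<-\tfrac12 .
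\]
\end{proposition}

\subsection{Initial data}

Let $J\ge q+3$ be an integer, to be fixed below. Put
\[
N=\lceil\e^{-J}\rceil,\qquad \delta=N^{-k},\qquad M=2kJ+1,
\]
so that $\e^M\le\delta^2$ for small $\e$. Take $\rho_\e$, $\bv_{\ap}$ and $\vartheta$ from Proposition~\ref{normal}, and choose $y_0$ with $\vartheta(0,y_0)=0$. We consider the solution $\bv=\bv_{\ap}+w$ with
\[
w(0)=\Big(0,\,-\frac\delta N\sqrt\sigma\,\sin N(y-y_0)\Big)\in\cH .
\]
Then $\|w(0)\|_{C^k}=O(1/N)$ and $X(0)=O(\delta/N)$.

Set $\vartheta_\pm(t,y)=\vartheta(\pm t,y)$, and define the normalized slope errors
\[
Z_\pm=\frac{Y_\pm-Y_{\pm,\ap}}{c_{\ap}\,(\partial_y\vartheta_\pm)^2},\qquad \cZ(t)=\max_{\pm,\,y}|Z_\pm(t,y)| .
\]
At $t=0$ we have $\cZ\le C\delta$ and $Z_+(0,y_0)\le-\delta/C$. We work on the maximal time interval on which
\begin{equation}\label{boot}
X\le\e^2\kappa^2\delta,\qquad \|w\|_{L^\infty}\le\e,\qquad \cZ\le1 .
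\end{equation}
There $G\lesssim\cZ+\|w\|_{L^\infty}$, so the solution remains smooth. By \eqref{interp} we have $\|w\|_{L^\infty}\lesssim\e\kappa\sqrt{\delta G}$, and therefore
\begin{equation}\label{small}
G\lesssim\delta+\cZ,\qquad \|w\|_{L^\infty}\lesssim\e\kappa(\delta+\cZ).
\end{equation}
In particular, the second inequality in \eqref{boot} is always strict.

\subsection{Growth of the slope}

The identities \eqref{riccati} hold for $\bv_{\ap}$ up to $O(\e^M)$. Subtracting them from those for $\bv$, we find that $\widetilde Y_\pm=Y_\pm-Y_{\pm,\ap}$ satisfies
\[
D_\pm\widetilde Y_\pm=-A\widetilde Y_\pm^2-(\pm2\partial_yc_{\ap}-D_\pm\log c_{\ap})\widetilde Y_\pm+O(\|w\|_{L^\infty}+\e^M).
\]
Here $D_\pm$ are the derivatives along the characteristics of the true solution. Differentiating \eqref{slow} in $y$, and using that $c_{\ap}$ is even in $t$, we get
\[
D_\pm\log|\partial_y\vartheta_\pm|=\mp\partial_yc_{\ap}\mp\kappa\cos\vartheta_\pm+O(\e\kappa).
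\]
Together with \eqref{small}, these two identities give
\begin{equation}\label{eqZ}
D_\pm Z_\pm=-A_\pm Z_\pm^2\pm2\kappa\cos\vartheta_\pm\,Z_\pm+O\big(\e\kappa(\delta+\cZ)\big),
\end{equation}
where $a_1\le A_\pm\le1/a_1$ for some $a_1>0$ independent of $J$.

Along the $+$ characteristic issued from $y_0$ we have $\dot\vartheta=-\kappa\sin\vartheta+O(\e\kappa)$ and $\vartheta(0)=0$. Hence $\vartheta=O(\e)$ on that curve. If $Z_*(t)$ denotes the value of $-Z_+$ there, then
\begin{equation}\label{lower}
\dot Z_*\ge2\kappa Z_*-C\e\kappa(\delta+\cZ).
\end{equation}
We distinguish three stages. Each estimate holds as long as \eqref{boot} does.

\paragraph{Linear stage.}
Define $T_0$ by $\delta e^{2\kappa T_0}=c_0\kappa$, where $c_0$ is a small constant. Note that $\e\kappa T_0\to0$. By \eqref{eqZ}, the logarithmic derivative of $\delta+\cZ$ is at most $2\kappa+C\e\kappa+C\cZ$. If $c_0$ is small, a continuity argument gives
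\[
\delta+\cZ\le C\delta e^{2\kappa t}\quad\text{on }[0,T_0],\qquad \int_0^{T_0}\cZ\,dt\le1 .
\]
Then \eqref{lower} yields $e^{-2\kappa t}Z_*(t)\ge Z_*(0)-C\e\kappa\delta T_0$. Hence $Z_*(T_0)\ge c_1\kappa$ for some $c_1>0$.

\paragraph{Transition.}
Let $C_1\ge6/a_1$ be a large constant, and let $T_1>T_0$ be the first time at which $\cZ=C_1\kappa$. Between $T_0$ and $T_1$, inequality \eqref{lower} gives $\dot Z_*\ge\kappa Z_*$. Thus
\[
T_1-T_0\le C/\kappa,\qquad \int_{T_0}^{T_1}\cZ\,dt\le C .
\]

\paragraph{Nonlinear stage.}
At any point where $|Z_\pm|=\cZ\ge C_1\kappa$, equation \eqref{eqZ} gives
\[
D_\pm Z_\pm\le-\tfrac12a_1\cZ^2 .
\]
So at time $T_1$ the maximum $\cZ$ is attained only by negative values of $Z_\pm$, and positive values cannot catch up with it afterwards. It follows that $\dot\cZ\ge\frac12a_1\cZ^2$ almost everywhere after $T_1$. This stage therefore lasts at most $C/\kappa$, and the integral of $\cZ$ over it is at most $2a_1^{-1}\log(1/\kappa)$.

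\subsection{End of the proof of Proposition \ref{break}}

We have shown that the maximal interval $[0,T_2]$ on which \eqref{boot} holds satisfies
\[
T_2=O(\kappa^{-1}|\log\e|),\qquad \int_0^{T_2}G\,dt\le C|\log\e| ,
\]
where, for small $\e$, the constant $C$ is independent of $J$. Since $k\ge3$, each of $X(0)$, $\e^M$ and $X^{4/3}$ is $O(\delta/N)$. Lemma~\ref{action} therefore gives
\[
X\le\e^{-C_2}\,\delta/N\quad\text{on }[0,T_2],
\]
for small $\e$, with $C_2$ independent of $J$.

We now fix $J>C_2+2q+5$. The first inequality in \eqref{boot} is then strict on $[0,T_2]$, and so is the second. Hence $\cZ(T_2)=1$. By the analysis of the nonlinear stage, one of $Z_\pm(T_2,\cdot)$ takes the value $-1$. At that point $Y_\pm=-j^2+O(\e)<-1/2$. The bounds on $\bv$ follow from \eqref{boot} and Proposition~\ref{normal}. \qed

\subsection{Genericity and proof of Theorems \ref{main} and \ref{generic}}

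Fix $\bar p$, $k\ge3$ and $\eta>0$. Let $\mathcal U_{k,\eta}$ be the interior, for the $C^\infty$ topology, of the set of data $(p_0,u_0,s_0)$ such that $\|(p_0-\bar p,u_0)\|_{C^k}<\eta$, the solution forms a shock, and $\sup_{t<T^*}\|(p-\bar p,u)\|_{L^\infty}<\eta$.

For small $\e$, the data of Proposition~\ref{break} belong to $\mathcal U_{k,\eta}$. Indeed, by continuous dependence, all nearby data have solutions that stay $O(\e)$ in $L^\infty$ on $[0,T_2]$ and satisfy the assumptions of Lemma~\ref{criterion} at time $T_2$.

Let $\mathcal G_{k,\eta}$ be the projection of $\mathcal U_{k,\eta}$ on the entropy component. It is an open set. We have just seen that its closure contains every resonant profile, so it is dense by Proposition~\ref{dense}. Thus $\mathcal U_{k,\eta}$ meets $\{\|s_0-\bar s\|_{C^k}<\eta\}$ for every $\bar s$. Since $k$ and $\eta$ are arbitrary, this proves Theorem~\ref{main}. Theorem~\ref{generic} follows from Baire's theorem, with $\mathcal G=\bigcap_{k\ge3}\mathcal G_{k,1/k}$. \qed

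\end{document}
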